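\documentclass[a4paper,11pt]{llncs}
\usepackage{fullpage,amsmath,amssymb}

\newcommand{\Oh}[1]{\ensuremath{\mathcal{O}\!\left( {#1} \right)}}
\newcommand{\occ}{\ensuremath{\mathit{occ}}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\List}{\operatorname{List}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Polynomial Lower Bounds for Updating\\ Deterministic Indexes and Dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
With randomization, a linear-space text index can be extended in constant time per symbol and searched in optimal time.  We show that without randomization, optimal search over large alphabets forces polynomial update time.  First, we prove that in the cell-probe model every deterministic dictionary for $n$ keys from a universe of size $n^{1 + \Theta (1)}$, with linear space and amortized insertion cost $u$, needs $\Omega (\log (\log n / \log (u \log n)))$ probes per lookup.  In particular, constant-time lookups require insertions costing $n^{\Omega (1)}$, which matches the known $\Oh{n^\epsilon}$ upper bound.  Second, we give a dictionary showing that this tradeoff is tight for the amortized cost of successful lookups, for every $u$ from $\log^4 n$ to $n$.  Third, we carry the lower bound over to position heaps, suffix trees and all other deterministic indexes, even when the text changes only by appending and all patterns have length two.
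\end{abstract}

\section{Introduction} \label{sec:intro}

Suffix trees and position heaps~\cite{EMOW11,Kuc11} store a text of length $n$ in linear space and report the $\occ$ occurrences of a pattern of length $m$ in optimal $\Oh{m + \occ}$ time.  Much work has gone into keeping this performance when the text changes and the alphabet is large.  Gagie, Hon and Ku~\cite{GHK12} built position heaps in linear time independent of the alphabet size, and obtained worst-case update bounds by limiting the length of the patterns; searches in their dynamic index take $\Oh{m \log n + \occ}$ time.  For a growing text over an alphabet of size $\sigma$, Fischer and Gawrychowski~\cite{FG15} gave a deterministic index whose searches are slower than optimal only by an additive $\Oh{(\log \log \sigma)^2 / \log \log \log \sigma}$.  Kucherov and Nekrich~\cite{KN26} recently achieved optimal search time with constant time per appended symbol, with high probability, for any integer alphabet.  They use randomization only in their dictionaries.  Can a deterministic index have optimal search time and fast updates?

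The same question about dictionaries is much older.  A static set can be stored in linear space with constant-time lookups~\cite{FKS84}, and randomized hashing adds updates in constant expected amortized time~\cite{DKM94}.  The best deterministic dictionary with constant-time lookups, due to Hagerup, Miltersen and Pagh~\cite{HMP01}, takes $\Oh{n^\epsilon}$ time per update for any fixed $\epsilon > 0$.  Those with polylogarithmic update time have superconstant lookup time~\cite{AT07,Pag00}.  Dietzfelbinger et al.~\cite{DKM94} showed in 1988 that polynomial update time is necessary for a restricted class of hashing schemes, and Sundar~\cite{Sun91} proved a superconstant bound in another hashing model.  For unrestricted data structures, a recent preprint~\cite{Ran26} shows that insertions and lookups cannot both take constant time in linear space, which settles the first problem on Thorup's list in memory of P\u{a}tra\c{s}cu~\cite{Tho13}.  That statement leaves room for constant-time lookups with, say, polylogarithmic insertions, and we know of no earlier result that excludes them.

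In this paper we show that polynomial update time is necessary, and we determine the tradeoff between insertions and successful lookups.  Section~\ref{sec:dictionaries} defines the model.  Sections~\ref{sec:focus} and~\ref{sec:batch} develop two sampling tools, which we use in Section~\ref{sec:adversary} to build a hard sequence of insertions.  In Section~\ref{sec:guessing} we conclude that, for $w$-bit cells, linear space and a universe of size $n^{1 + \Omega (1)}$, update cost $u$ and lookup cost $t$ satisfy
\[t = \Omega \left( \log \frac{\log n}{\log (u w)} \right)\,.\]
This holds even if both costs are amortized and lookups may rearrange the memory.  In Section~\ref{sec:upper} we match the bound for successful lookups.  Our upper bound is in the cell-probe model and is not explicit, and its unsuccessful lookups are slower; we do not obtain a tight bound for those, nor for the word RAM.  Finally, in Section~\ref{sec:index} we show that a deterministic linear-space index with optimal search time over a large alphabet needs $n^{\Omega (1)}$ time per appended symbol.  Thus randomization makes the difference between polynomial and constant update time in Kucherov and Nekrich's theorem.

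We borrow batches of decreasing sizes from the chronogram method of Fredman and Saks~\cite{FS89}, and the elimination of probes by publishing cells from lower bounds for predecessor search~\cite{Ajt88,PT06}.  Answering a probe from an old copy of the memory is in the spirit of Verbin and Zhang~\cite{VZ13}.  The main difficulty is that, with a large update budget, a dictionary can maintain many hash tables at once and decide later which one to consult.  If lookups may choose a table at random then this really works, as \"Ostlin and Pagh~\cite{OP02} showed.  Our adversary therefore attacks all the tables in parallel, with a separate distribution of keys for each, and we track the total mass of these distributions.

\section{Dictionaries} \label{sec:dictionaries}

We write $[N]$ for $\{1, \ldots, N\}$ and take logarithms to base 2.  A dictionary stores a set of at most $n \geq 2$ keys from $[U]$, where $U \geq 2 n$, in a memory of $S$ cells of $w$ bits, where $n \leq S \leq 2^w$.  It supports inserting an absent key and looking up whether a key is present.  In the cell-probe model an operation adaptively reads and writes cells, computation is free, and nothing but the memory is kept between operations.  All dictionaries in this paper are deterministic and always correct.  For positive integers $u$ and $t$, we say a dictionary has \emph{update cost} $u$ and \emph{lookup cost} $t$ if, starting from the empty set, every sequence of at most $n$ insertions and any number $q$ of successful lookups makes at most $u n + t q$ probes.  Worst-case or amortized time bounds on a word RAM imply such bounds, up to constant factors.

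We first make lookups read-only and their cost worst-case.  After each insertion, as long as there is a present key whose lookup would make more than $2 t$ probes, perform such a lookup.  If we perform $q$ of them altogether then $2 t q \leq u n + t q$, so the process stops and makes at most $2 u n$ probes in total.  In each resulting state, we can decide whether $x$ is present by running its lookup for at most $2 t$ probes, keeping any writes to ourselves, and rejecting if it has not finished.

Call a sequence of at most $n$ distinct keys a \emph{history}.  We have just associated a memory state with every history.  If $H H'$ is a history, let $\cost (H' \mid H)$ be the sum, over the insertions of $H'$ performed after $H$, of the number of cells in which the states before and after that insertion differ.  Padding with dummy probes, we obtain the following normal form.

\begin{lemma} \label{lem:normal}
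After doubling $u$ and $t$, we may assume that $\cost (H \mid \emptyset) \leq u n$ for every history $H$, and that each key $x$ has a decision tree which makes exactly $t$ probes on any memory contents and accepts the state of a history $H$ if and only if $x$ is in $H$.
\end{lemma}

Until the end of Section~\ref{sec:guessing} we fix a dictionary in this form and the parameters
\begin{gather*}
L = 3^t\,, \quad X = 6 L^2 u\,, \quad Z = 2 t X\,, \quad \Lambda = (2 L (L + Z))^L\,, \quad \gamma = \frac{1}{4 L \Lambda}\,, \quad D = \frac{Z}{\gamma}\,,\\
J = c_0 (L (L + D))^L\,, \quad \varepsilon = J^{-6}\,, \quad \beta = w J^{20}\,, \quad r_h = \beta^{3 \cdot 6^h} \quad (0 \leq h \leq t)\,,
\end{gather*}
where $c_0$ is a sufficiently large absolute integer constant.  Notice that $t$, $L$, $X$, $Z$, $\Lambda$, $1 / \gamma$ and $D + 2$ are all at most $J$, and that $\log r_t = 2^{\Oh{t}} \log (2 u w)$.  We will derive a contradiction from the assumptions
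\begin{equation} \label{eq:assume}
n \geq r_t \qquad \mbox{and} \qquad U / n \geq \varepsilon^{-2} (8 r_t S / n)^L\,.
\end{equation}

Our adversary must prepare for sets and functions that depend on a small amount of information about the future.  Its \emph{record} at any moment consists of a description of the dictionary, the parameters, and everything it has constructed so far.  We call a finite object \emph{$a$-simple} with respect to a record if a fixed universal machine outputs it when given that record and some program of fewer than $w J a$ bits.  For any record there are fewer than $2^{w J a}$ such objects.  The adversary itself need not be computable.

We use Hoeffding's and McDiarmid's inequalities in the following form~\cite{McD89}.  If changing one of $k$ independent variables changes a function of them by at most $\Delta$, then the function exceeds its mean by $z$ or more with probability at most $\exp (- 2 z^2 / (k \Delta^2))$, and likewise for falling below its mean.

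\section{Focusing a Measure} \label{sec:focus}

A \emph{measure} $\nu$ gives the keys nonnegative rational weights that sum to at most 1, and we write $\| \nu \|^2 = \sum_x \nu (x)^2$.  An \emph{address function} is a partial function from $[U]$ to $[S]$.  We abbreviate $\nu (\{x : f (x) = y\})$ to $\nu (f = y)$.  Given $\nu$ and an address function $f$, we want a measure $\nu'$ that looks like $\nu$ but on which $f$ takes few values.  For example, if $f$ is a hash function then keys drawn from $\nu'$ crowd into a few buckets.

Another address function $g$ may become concentrated as a side effect.  We will show that this happens only where $f$ nearly determines $g$.  For an integer $R \geq 1$, let
\[\List (y) = \{c \in [S] : \nu (f = y,\ g = c) \geq \nu (f = y) / R\}\]
if $\nu (f = y) > 0$, and let $\List (y)$ be empty otherwise.  Each list has at most $R$ elements.  Define
\[K (\nu, f, g, R) = \{x \in \dom f \cap \dom g : g (x) \in \List (f (x))\}\,.\]

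Fix a record and a positive integer $a \leq S$, and let $k = \beta a$.  Call $y$ \emph{rare} if $\nu (f = y) < \varepsilon / (2 S)$; the rare values have total mass at most $\varepsilon / 2$.  Draw $y_1, \ldots, y_k$ independently, choosing each value $y$ that is not rare with probability $\nu (f = y)$, and a dummy value with the remaining probability.  Let $\nu_y$ be $\nu$ conditioned on $f = y$, or zero for the dummy value, and let $\nu' = \frac{1}{k} \sum_j \nu_{y_j}$.  Then $\Ex \nu'$ is the restriction of $\nu$ to the keys on which $f$ is defined and not rare.  Hence, for a fixed set $A$, we have $|\nu' (A) - \nu (A \cap \dom f)| \leq \varepsilon$ except with probability $2 \exp (- \varepsilon^2 k / 2)$.

Now fix $A$, $g$ and $R$, and let $K = K (\nu, f, g, R)$.  Define vectors $V_1, \ldots, V_k$ indexed by $[S]$ by
\[V_j (c) = \nu_{y_j} (\{x \in A \setminus K : g (x) = c\})\,,\]
and let $V$ be their average.  If $V_j (c) > 0$ then $c \notin \List (y_j)$, so $V_j (c) < 1 / R$.  The entries of $V_j$ sum to at most 1, so $\| V_j \|^2 \leq 1 / R$ and, by independence, $\Ex \| V - \Ex V \|^2 \leq 1 / (k R)$.  By the Cauchy--Schwarz inequality,
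\[\max_{|C| \leq a R}\ \sum_{c \in C} (V (c) - \Ex V (c))\]
has mean at most $\sqrt{a R / (k R)} = \beta^{- 1 / 2} \leq \varepsilon / 2$.  Changing one $y_j$ changes this maximum by at most $1 / k$, so it is at most $\varepsilon$ except with probability $\exp (- \varepsilon^2 k / 2)$.  Also, $\sum_{c \in C} \Ex V (c) \leq \nu (\{x \in A : g (x) \in C\})$.

Finally, if $y = f (x)$ is not rare and is drawn $N$ times, then $\nu' (x) = \nu (x) N / (k \nu (f = y))$.  Therefore
\[\Ex \nu' (x)^2 \leq \nu (x)^2 \left( 1 + \frac{1}{k \nu (f = y)} \right) \leq \nu (x)^2 \left( 1 + \frac{2 S}{\varepsilon k} \right) \leq \frac{2 S}{a}\, \nu (x)^2\,.\]
All other keys have $\nu' (x) = 0$, so $\| \nu' \|^2 \leq (4 S / a) \| \nu \|^2$ with probability at least $1 / 2$.  There are fewer than $2^{3 w J a}$ triples of $a$-simple objects and $\varepsilon^2 k = w J^8 a$.  A union bound gives the following lemma.

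\begin{lemma} \label{lem:focus}
Given a record, a measure $\nu$, an address function $f$ and $a \leq S$, there is a measure $\nu'$ such that
\begin{enumerate}
\item[(i)] $f$ is defined on the support of $\nu'$ and takes at most $\beta a$ values there;
\item[(ii)] $|\nu' (A) - \nu (A \cap \dom f)| \leq \varepsilon$ for every $a$-simple set $A$;
\item[(iii)] for all $a$-simple $A$, $g$ and $R$, and every set $C$ of at most $a R$ cells,
\[\nu' (\{x \in A \setminus K (\nu, f, g, R) : g (x) \in C\}) \leq \nu (\{x \in A : g (x) \in C\}) + \varepsilon\,;\]
\item[(iv)] $\| \nu' \|^2 \leq (4 S / a) \| \nu \|^2$.
\end{enumerate}
\end{lemma}

We say $\nu'$ is obtained by \emph{focusing $\nu$ on $f$ at scale $a$}.  It is important that the set $C$ in (iii) need not be simple.

\section{Choosing a Batch} \label{sec:batch}

We also need a batch of keys that represents a probability distribution $\pi$ on $[U]$ and has few accidental collisions.  Fix a record and a positive integer $a$, and let $k = \beta a$.  Call a list $f_1, \ldots, f_d$ of address functions \emph{admissible} if $d \leq D + 1$ and each $f_j$ is $a$-simple with respect to the record extended by $f_1, \ldots, f_{j - 1}$.  There are at most $2^{w J^2 a}$ admissible lists.

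Fix a nonempty admissible list and let $p = \pi (\dom f_d)$.  Draw $x_1, \ldots, x_k$ independently from $\pi$.  The number of indices $i$ with $x_i \in \dom f_d$ is within $\varepsilon k$ of $p k$, except with probability $2 \exp (- 2 \varepsilon^2 k)$.  Call such an index \emph{private} if $f_d (x_i)$ is not equal to $f_j (x_{i'})$ for any $j \leq d$ and $i' \neq i$.

Suppose $\pi (f_d = c) \leq 1 / (\beta k)$ for every cell $c$.  The keys other than $x_i$ exclude fewer than $d k$ cells, so $i$ is private with probability at least $p - d / \beta \geq p - \varepsilon / 2$.  Private indices have distinct values of $f_d$.  Replacing one key can therefore destroy the privacy of only its own index and at most $d$ others so, by symmetry, it changes the number of private indices by at most $d + 1 \leq J$.  That number is thus at least $(p - \varepsilon) k$, except with probability $\exp (- \varepsilon^2 k / (2 J^2)) = \exp (- w J^6 a / 2)$.  A union bound over the admissible lists gives our second tool.

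\begin{lemma} \label{lem:batch}
Given a record, a distribution $\pi$ and $k = \beta a$, there are keys $x_1, \ldots, x_k$ such that, for every nonempty admissible list $f_1, \ldots, f_d$ with $p = \pi (\dom f_d)$,
\begin{enumerate}
\item[(i)] at least $(p - \varepsilon) k$ indices $i$ have $x_i \in \dom f_d$;
\item[(ii)] if $\pi (f_d = c) \leq 1 / (\beta k)$ for every $c$, then all but at most $2 \varepsilon k$ of those indices are private.
\end{enumerate}
\end{lemma}

\section{Building a Hard Sequence of Insertions} \label{sec:adversary}

The adversary traverses a complete ternary tree of height $t$, depth-first from left to right, and inserts a batch at each of the $L$ leaves.  Each level of the tree serves to eliminate one probe.  For example, suppose lookups make a single probe.  The first batch is large, and shows that few keys can rely on popular cells, since those cells cannot hold enough information.  The second batch is smaller, and reveals which unpopular cell the dictionary writes for a given key.  The third batch is smaller again, but is drawn from keys that share very few of those cells, which makes them popular after all.

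We denote the children of a node $v$ by $v1$, $v2$ and $v3$.  A node $v$ of height $h$ has a \emph{scale} $a_v$ and a \emph{ceiling} $b_v = a_v r_h$.  The root has scale $\lfloor n / r_t \rfloor \geq n / (2 r_t)$.  If $h \geq 1$ and $r = r_{h - 1}$, so that $b_v = a_v r^6$, then
\[a_{v1} = a_v r^5\,, \qquad a_{v2} = a_v r^3\,, \qquad a_{v3} = a_v r^2\,.\]
The children's intervals from scale to ceiling lie within their parent's, have disjoint interiors, and decrease from left to right.  The batch at a leaf $\ell$ has size $k_\ell = \beta a_\ell$, and $b_\ell = \beta^3 a_\ell$.  The scales of consecutive leaves therefore decrease by a factor of at least $\beta^3$.  It follows that
\begin{equation} \label{eq:sums}
\sum_{\ell'\ \mathrm{after}\ \ell} X k_{\ell'} \leq a_\ell
\qquad \mbox{and} \qquad
\sum_{\ell'\ \mathrm{below\ or\ after}\ v} X k_{\ell'} \leq \frac{b_v}{2}\,,
\end{equation}
where, here and later, a node counts as being below itself.

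\subsection*{Controlling amortization}

Call a history $H$ \emph{$\lambda$-calm} if $\cost (H' \mid H) \leq \lambda |H'|$ whenever $H H'$ is a history.  We can make any history $H$ $\lambda$-calm by appending a possibly empty $H'$ that maximizes $\cost (H' \mid H) - \lambda |H'|$, and this $H'$ has $\cost (H' \mid H) \geq \lambda |H'|$.  Before the traversal we make the empty history $2 u$-calm, which takes at most $n / 2$ insertions.

The $j$th leaf starts with a $(j + 1) u$-calm history, inserts at most $k = k_\ell$ keys, and then appends some $H'$ to make the history $(j + 2) u$-calm.  Since $(j + 2) u |H'| \leq (j + 1) u (k + |H'|)$, we have $|H'| \leq (j + 1) k$.  The leaf thus inserts at most $(j + 2) k \leq X k$ keys and changes at most $(j + 1) (j + 2) u k \leq X k$ cells.  By~\eqref{eq:sums} at the root, there is always room for the next batch.

\subsection*{The traversal}

A \emph{chain} is a sequence $(\nu_0, f_1, \nu_1, \ldots, f_q, \nu_q)$ in which $\nu_0$ is the uniform distribution on $[U]$ and each $\nu_i$ is obtained by focusing $\nu_{i - 1}$ on $f_i$.  We call $\nu_q$ the measure of the chain.  When we enter a node $v$ it has a \emph{pool}, which is a list of chains, and we write $\mu_v$ for the sum of their measures.  The total mass $|\mu_v|$ may exceed 1.  The root's pool contains only the chain $(\nu_0)$.

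At a leaf $\ell$, let $\pi_\ell = \mu_\ell / |\mu_\ell|$, or let $\pi_\ell$ be uniform if $\mu_\ell = 0$.  We apply Lemma~\ref{lem:batch} to $\pi_\ell$, $a_\ell$ and the record on entering $\ell$.  Admissibility at $\ell$ always refers to this record, which does not contain the batch.  We insert the keys $x_1, \ldots, x_{k_\ell}$, skipping any already present, and calm the history as above.  Let $W_\ell$ be the set of cells changed during all these insertions.

We then choose greedily a list $F_\ell$ of address functions that explain $W_\ell$.  Say $f$ \emph{covers} a cell of $W_\ell$ if that cell is $f (x_i)$ for some $i$.  Starting from the empty list, we keep appending functions $f$ such that the list stays admissible and $f$ covers at least
\begin{equation} \label{eq:greedy}
\frac{k_\ell}{2 t} \max \{\gamma, \pi_\ell (\dom f)\}
\end{equation}
cells not covered before, until there is no such function.  Since $|W_\ell| \leq X k_\ell$, we end with $|F_\ell| \leq D$ and $\sum_{f \in F_\ell} \pi_\ell (\dom f) \leq Z$.

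At an internal node $v$, we give $v$'s pool to both $v1$ and $v2$ and traverse their subtrees.  We then build the pool of $v3$.  Take each leaf $\ell$ below $v2$, each chain $(\nu_0, f_1, \ldots, f_q, \nu_q)$ in $\ell$'s pool, and each entry $f$ of the list $f_1, \ldots, f_q$ followed by $F_\ell$, counting repetitions separately.  We focus $\nu_q$ on $f$ at scale $a_v$, using the record at the end of $v2$, and put the extended chain in the pool of $v3$.  Finally we traverse the subtree of $v3$.

\subsection*{The sizes of the pools}

Suppose $j$ leaves are finished when we enter $v$.  We claim that the pool of $v$ has at most $(L (L + D))^j$ chains, each with $q \leq j$, and that $|\mu_v| \leq (2 L (L + Z))^j$.  First and second children inherit these bounds.  A third child takes chains from at most $L$ leaves, all satisfying the bounds for $j - 1$, and extends each chain by one step in at most $L + D$ ways.  By Lemma~\ref{lem:focus}(ii), its mass is at most
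\[\sum_\ell \Big( L |\mu_\ell| + \sum_{f \in F_\ell} \mu_\ell (\dom f) \Big) + J \varepsilon \leq L (L + Z) (2 L (L + Z))^{j - 1} + 1\,,\]
which proves the claim.

By Lemma~\ref{lem:focus}(iv), the measure $\nu$ of any chain has $\| \nu \|^2 \leq (8 r_t S / n)^L / U$.  By~\eqref{eq:assume}, it gives any $n$ keys a total mass of at most $\sqrt{n}\, \| \nu \| \leq \varepsilon$.  Together with~\eqref{eq:sums}, this establishes the facts we need about the construction.

\begin{lemma} \label{lem:sizes}
Every node $v$ has at most $J$ chains, each with at most $L$ focusing steps, and $|\mu_v| \leq \Lambda$.  Every set of at most $n$ keys has mass at most $J \varepsilon$ under $\mu_v$.  At most $b_v / 2$ cells change after we enter $v$, and at most $a_\ell$ cells change after we leave a leaf $\ell$.
\end{lemma}

\section{Guessing the Probes} \label{sec:guessing}

Let $M$ be the memory at the end of the traversal.  We now try to run lookups on $M$ while knowing very little of it.  Working from the root down, we define for each node $v$ at depth $i$ a set $A_v$ of keys and, for each $x \in A_v$, \emph{guesses} at the answers to the first $i$ probes in the decision tree of $x$.  The root's set is $[U]$.  If $v$ is internal, let $g_v (x)$ be the cell that the decision tree probes next, given these guesses; thus $g_v$ is an address function with domain $A_v$.  The children keep the guesses made so far and each add one.
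\begin{itemize}
\item Let $P_{v1}$ be the set of cells $c$ with $\mu_v (g_v = c) \geq \Lambda / a_{v1}$, so $|P_{v1}| \leq a_{v1}$.  Let $A_{v1} = \{x \in A_v : g_v (x) \in P_{v1}\}$.  The new guess is the content of $g_v (x)$ in $M$.
\item Let $A_{v2} = A_v \setminus A_{v1}$.  The new guess is the content that $g_v (x)$ had when we entered $v2$.
\item Let $P_{v3}$ be a set of at most $a_{v3}$ cells, which we choose below, and let $A_{v3} = \{x \in A_v : g_v (x) \in P_{v3}\}$.  The new guess is the content of $g_v (x)$ in $M$.
\end{itemize}
Only the guesses added at second children can disagree with $M$.

Given the record on entering $v$, we can compute $A_v$ and its guesses, and also $g_v$ and $A_{v2}$ if $v$ is internal, from the sets $P$ on the path from the root to $v$ and their contents in $M$.  Scales increase along that path, so this information takes $\Oh{t w a_v}$ bits.  Naming a node, a chain or a step of a chain takes $\Oh{\log J}$ bits.  Since $c_0$ is large, any object that one of the fixed procedures below computes from a record containing this one, this information, a few such names and $\Oh{w a_v}$ further bits is $a_v$-simple.  It is then also $a$-simple for every $a \geq a_v$.

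Let $\omega (v) = \mu_v (A_v)$.  The root has $\omega = 1$, and $\omega (v) = \omega (v1) + \omega (v2)$ because $v1$ and $v2$ have the same pool as $v$.  Summing over the tree,
\begin{equation} \label{eq:flow}
\sum_{\ell\ \mathrm{leaf}} \omega (\ell) = 1 + \sum_{v\ \mathrm{internal}} \omega (v3)\,.
\end{equation}
We will show that the sum on the right already accounts for nearly all the mass at the leaves.

Let $v$ be internal and let $\ell$ be a leaf below $v2$.  Let $C (\ell, v)$ consist of the cells changed between entering $v2$ and entering $\ell$, the cells changed after leaving $\ell$, and the cells $c$ with $\pi_\ell (g_v = c) > 1 / (\beta k_\ell)$.  By Lemma~\ref{lem:sizes}, $|C (\ell, v)| \leq b_{v2} / 2 + \beta k_\ell \leq b_{v2}$.  We call the keys in
\[E (\ell, v) = \{x \in A_{v2} : g_v (x) \in C (\ell, v), \mbox{ or } g_v (x) = f (x) \mbox{ for some } f \in F_\ell\}\]
\emph{exposed}.

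\subsection*{Exposed mass reappears at the third child}

Fix an internal node $v$ of height $h$, and write $g = g_v$ and $r = r_{h - 1}$.  Consider a leaf $\ell$ below $v2$ and a chain $(\nu_0, f_1, \ldots, f_q, \nu_q)$ in its pool, and write $C = C (\ell, v)$.  Some prefix of this chain, ending at $\nu_s$ say, is in the pool of $v$, and its later steps were performed at nodes below $v2$, at scales at least $a_{v2}$.  Define
\[K_i = K (\nu_{i - 1}, f_i, g, r) \quad (s < i \leq q)\,, \qquad K_f = \{x : g (x) = f (x)\} \quad (f \in F_\ell)\,,\]
and let $B_i = A_{v2} \setminus (K_{s + 1} \cup \cdots \cup K_i)$ for $s \leq i \leq q$.

The objects $B_{i - 1}$, $g$ and $r$ are $a_v$-simple with respect to the record used in step $i$, which contains the earlier steps of the chain.  Also, $|C| \leq a_{v2} r$.  Lemma~\ref{lem:focus}(iii) therefore gives
\[\nu_i (\{x \in B_i : g (x) \in C\}) \leq \nu_{i - 1} (\{x \in B_{i - 1} : g (x) \in C\}) + \varepsilon\]
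for $s < i \leq q$.  Since $\nu_s \leq \mu_v$, the definition of $A_{v2}$ gives
\[\nu_s (\{x \in A_{v2} : g (x) \in C\}) \leq b_{v2} \Lambda / a_{v1} = \Lambda / r \leq \varepsilon\,.\]
An exposed key is in some $K_i$, in some $K_f$, or in $B_q$ with $g (x) \in C$.  Hence
\begin{equation} \label{eq:caught}
\nu_q (E (\ell, v)) \leq \sum_{s < i \leq q} \nu_q (K_i) + \sum_{f \in F_\ell} \nu_q (K_f) + (L + 1) \varepsilon\,.
\end{equation}

Each set $K$ on the right of~\eqref{eq:caught} has its own chain in the pool of $v3$, whose measure $\nu'$ is obtained by focusing $\nu_q$ on the corresponding function $f_i$ or $f$.  The set $K$ lies in the domain of that function and is $a_v$-simple at the end of $v2$, so $\nu' (K) \geq \nu_q (K) - \varepsilon$ by Lemma~\ref{lem:focus}(ii).  That function takes at most $\beta a_v$ values on the support of $\nu'$ and, within $K$, each of its values leaves at most $r$ possibilities for $g$.  Thus $g$ takes at most $\beta a_v r$ values on the intersection of $K$ with the support of $\nu'$.

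We choose $P_{v3}$ to be the set of all these values, over all $\ell$, all chains and all $K$.  There are at most $J$ chains in the pool of $v3$, so $|P_{v3}| \leq J \beta a_v r \leq a_{v3}$, as promised.  Each $K$ is a subset of $A_v$, so $\nu' (A_{v3}) \geq \nu' (K)$.  We now sum~\eqref{eq:caught} over at most $L$ leaves and $J$ chains per leaf.  The errors total at most $(L + 1) L J \varepsilon + J \varepsilon \leq J^3 \varepsilon$, which proves the next lemma.

\begin{lemma} \label{lem:transfer}
For every internal node $v$,
\[\sum_{\ell\ \mathrm{below}\ v2} \mu_\ell (E (\ell, v)) \leq \omega (v3) + J^3 \varepsilon\,.\]
\end{lemma}

\subsection*{Nearly all the mass at a leaf is exposed}

Fix a leaf $\ell$ and write $k = k_\ell$.  Call an internal node $v$ \emph{relevant} if $\ell$ is below $v2$; there are at most $t$ such nodes.  Each key in $A_\ell$ has guesses for all $t$ probes, and these lead its decision tree to accept or reject.  Among the keys of $A_\ell$ that are not in $E (\ell, v)$ for any relevant $v$, let $B^+$ be those whose guesses lead to accepting and let $B^-$ be the rest.

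Suppose the guesses for some $x \in B^+ \cup B^-$ lead to the wrong verdict about the final set.  Then one of them disagrees with $M$, so for some relevant $v$ the cell $g_v (x)$ changed after we entered $v2$.  That cell is not in $C (\ell, v)$, so it is in $W_\ell$.

It follows that each key in $B^+$ either is in the final set or has $g_v (x) \in W_\ell \setminus C (\ell, v)$ for some relevant $v$.  Every cell $c$ outside $C (\ell, v)$ has $\pi_\ell (g_v = c) \leq 1 / (\beta k)$, and $|W_\ell| \leq X k$.  By Lemma~\ref{lem:sizes},
\[\mu_\ell (B^+) \leq J \varepsilon + \Lambda t X / \beta \leq 2 J \varepsilon\,.\]

Now let $p = \pi_\ell (B^-)$ and suppose $p \geq \gamma$.  We can compute $B^-$ from the record on entering $\ell$, the list $F_\ell$, the information describing the guesses, and the addresses of the at most $a_\ell$ cells changed after $\ell$.  We need neither the batch nor $W_\ell$.  Therefore $F_\ell$ stays admissible if we append to it the restriction to $B^-$ of a constant function or of any relevant $g_v$.

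By Lemma~\ref{lem:batch}(i), at least $(p - \varepsilon) k > 0$ indices $i$ have $x_i \in B^-$.  All these keys are in the final set, so their guesses lead to the wrong verdict.  Hence there is a relevant $v$ such that at least $(p - \varepsilon) k / t$ of these indices have $g_v (x_i) \in W_\ell$.  Let $g$ be the restriction of $g_v$ to $B^-$.  Its values avoid $C (\ell, v)$, so Lemma~\ref{lem:batch}(ii) applies to $F_\ell$ followed by $g$.  The number of private indices with $g (x_i) \in W_\ell$ is thus at least
\[(p - \varepsilon) k / t - 2 \varepsilon k \geq p k / (2 t)\,,\]
because $p / (2 t) \geq 1 / (2 J^2) \geq 3 \varepsilon$.

The cells $g (x_i)$ for these indices are distinct, and no $f \in F_\ell$ covers any of them: $g (x_i) \neq f (x_{i'})$ for $i' \neq i$ because $i$ is private, and $g (x_i) \neq f (x_i)$ because $x_i$ is not exposed.  So $g$ meets the threshold~\eqref{eq:greedy}, and the greedy construction of $F_\ell$ would not have stopped.  We conclude that $p < \gamma$, so $\mu_\ell (B^-) \leq \Lambda \gamma = 1 / (4 L)$, and we have the following bound.

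\begin{lemma} \label{lem:leaf}
For every leaf $\ell$,
\[\omega (\ell) \leq \sum_{v\ :\ \ell\ \mathrm{below}\ v2} \mu_\ell (E (\ell, v)) + 2 J \varepsilon + \frac{1}{4 L}\,.\]
\end{lemma}

\subsection*{The tradeoff}

There are $L$ leaves and fewer than $L$ internal nodes, so Lemmas~\ref{lem:transfer} and~\ref{lem:leaf} give
\[\sum_{\ell\ \mathrm{leaf}} \omega (\ell) \leq \sum_{v\ \mathrm{internal}} \omega (v3) + L J^3 \varepsilon + 2 L J \varepsilon + \frac{1}{4} < 1 + \sum_{v\ \mathrm{internal}} \omega (v3)\,.\]
This contradicts~\eqref{eq:flow}, so one of the assumptions in~\eqref{eq:assume} is false.  If the first is false then $\log n \leq 2^{\Oh{t}} \log (2 u w)$.  If the second is false then $\log (U / n) \leq 2^{\Oh{t}} \log (2 u w S / n)$.  The doubling in Lemma~\ref{lem:normal} affects only the constants, and we arrive at our main theorem.

\begin{theorem} \label{thm:lower}
There is an absolute constant $c$ such that every deterministic dictionary for $n$ keys from $[U]$ in $S \geq n$ cells of $w$ bits, with update cost $u$ and lookup cost $t$, satisfies
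\[2^{c t} \geq \min \left\{ \frac{\log n}{\log (2 u w)}\,,\ \frac{\log (U / n)}{\log (2 u w S / n)} \right\}\,.\]
\end{theorem}

If $U \geq n^{1 + \delta}$ with $0 < \delta \leq 1$, then both fractions are at least $\delta \log n / \log (2 u w S / n)$, which gives the following form.

\begin{corollary} \label{cor:polynomial}
If $U \geq n^{1 + \delta}$ for a constant $0 < \delta \leq 1$, then $2 u w S / n \geq n^{\delta / 2^{c t}}$.  In particular, with $w = \Oh{\log n}$ and $S = n^{1 + o (1)}$, constant lookup cost requires update cost $n^{\Omega (1)}$.
\end{corollary}

For polynomial universes, either kind of polynomial overhead is also sufficient for constant-time lookups.  We can spend $\Oh{n^\epsilon}$ time per update~\cite{HMP01}, or $\Oh{n^{1 + \epsilon}}$ space on a trie of constant depth.

\section{Matching the Lower Bound} \label{sec:upper}

In the hashing model of Dietzfelbinger et al., lookup time $t$ forces update time $\Omega (n^{1 / t})$, whereas our exponent decreases exponentially with $t$.  We now show that in the cell-probe model the exponential decrease is correct.  We combine the logarithmic method of Bentley and Saxe~\cite{BS80} with a binary search over its levels.  The search may occasionally fail to find a key that is present, in which case we insert that key again.  The notation in this section is independent of the previous four.

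Assume that $n$ is large, $w = \Theta (\log n)$, $U = n^{\Oh{1}}$ and $\log^4 n \leq u \leq n$.  Let
\[B = \lceil u^{1 / 3} \rceil\,, \qquad R = \lceil n / \log n \rceil\,, \qquad \lambda = \lceil 12 \log n \rceil\,, \qquad \Gamma = \lceil n \log (U + 1) \rceil + 2\,,\]
and let $k = \Oh{\log n / \log u}$ be the least integer with $B^k > n + \Gamma$.  By a \emph{static table} we mean the dictionary of Fredman, Koml\'os and Szemer\'edi~\cite{FKS84}, which stores $s$ keys in $\Oh{s + 1}$ cells with constant-time lookups.  Since computation is free, we can build one deterministically with $\Oh{s + 1}$ probes.

We first fix functions $h_{i, e} : [U] \to [R]$ for $0 < i < k$ and $0 \leq e \leq n + \Gamma$.  There are at most $n^2$ of them, and they are part of the algorithm rather than the memory.  For a set $Q$ of at most $n$ keys, call a triple $(x, i, e)$ with $x \in Q$ \emph{crowded} if more than $\lambda$ keys of $Q$ share the value $h_{i, e} (x)$.  We claim that we can choose the functions so that every such $Q$ has fewer than $\Gamma$ crowded triples.

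To see this, choose them independently and uniformly at random, fix $Q$, and let $Y$ be the number of crowded triples for one function.  Summing over all ways of assigning disjoint subsets of $Q$, each of size more than $\lambda$, to some of the $R$ values, we get
\[\Ex 2^Y \leq \Big( 1 + \sum_{s > \lambda} \binom{n}{s} (2 / R)^s \Big)^R \leq (1 + 2^{- \lambda})^R\,,\]
because $\binom{n}{s} (2 / R)^s \leq (6 n / (s R))^s \leq 2^{- s}$.  The product of these expectations over all the functions is at most $\exp (n^2 R\, 2^{- \lambda}) < 4$.  By Markov's inequality, $Q$ has at least $\Gamma$ crowded triples with probability less than $(U + 1)^{- n}$.  There are at most $(U + 1)^n$ sets $Q$, so the claim follows.

Our dictionary is organized around a conceptual \emph{journal}, a sequence of keys with repetitions, to which each inserted key is appended.  Let $N$ be its length and let $N_i = B^i \lfloor N / B^i \rfloor$.  Let $Q_i$ be the set of keys in positions $N_i + 1, \ldots, N$, so that $Q_0$ is empty and $Q_k$ is the current set.  For $0 \leq i < k$, let $G_i$ be the set of keys in positions $N_{i + 1} + 1, \ldots, N_i$, so that $Q_{i + 1} = Q_i \cup G_i$.  We store $N$, a static table for each $G_i$ and, for $0 < i < k$, a \emph{filter} for $Q_i$.

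Filter $i$ is an array of $R$ buckets, among which the keys of $Q_i$ are distributed by $h_{i, e}$ with $e = \lfloor N / B^i \rfloor$.  A bucket with at most $\lambda$ keys points to a static table for them, and any other bucket is marked as full.  Given $x$, the filter says yes if the bucket of $x$ is full or its table contains $x$.  This takes $\Oh{1}$ probes.  The filter always says yes for $x \in Q_i$, and for other keys it says yes only when the bucket is full.  By convention, filter 0 always says no and filter $k$ always says yes.

To look up $x$, we use binary search to find an $i$ such that filter $i$ says no and filter $i + 1$ says yes, and we look for $x$ in $G_i$.  This takes $\Oh{1 + \log k}$ probes.  If $x$ is not there, then we search all of $G_0, \ldots, G_{k - 1}$ with $\Oh{k}$ probes and, if we find $x$, we append it to the journal again.

When we append $x$ again, it is in neither $Q_i$ nor $G_i$, and hence not in $Q_{i + 1}$.  So $i + 1 < k$ and the bucket of $x$ in filter $i + 1$ is full.  The triple $(x, i + 1, e)$ with $e = \lfloor N / B^{i + 1} \rfloor$ is therefore crowded for the set of all keys ever inserted.  Afterwards $x$ is in $Q_{i + 1}$ for as long as $e$ is unchanged, so no triple arises twice.  Thus there are fewer than $\Gamma$ repetitions in the journal and $N$ stays below $n + \Gamma$, however many lookups we perform.

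Appending a key rebuilds at most one bucket in each filter, with $\Oh{k \lambda}$ probes in all.  Whenever $N$ becomes a multiple of $B^i$, we empty filter $i$ using a list of its nonempty buckets, and we rebuild $G_i$ from the new key and the old $G_0, \ldots, G_i$.  This takes $\Oh{B^{i + 1}}$ probes.  All the appending and all the slow successful lookups therefore take
\[\Oh{(n + \Gamma) k (B + \lambda)} = \Oh{n B \log^2 n} = \Oh{n u^{5 / 6}}\]
probes, which is at most $u n$.

The arrays of buckets take $\Oh{k R} = \Oh{n}$ cells.  We allocate the buckets' tables by doubling, from an area that is reset when the filter is emptied.  Then $G_i$ and the tables of filter $i$ take $\Oh{\min \{n, B^{i + 1}\}}$ cells.  Since $n + \Gamma \leq n B$, these terms also sum to $\Oh{n}$.  Combining this construction with Theorem~\ref{thm:lower}, we obtain a tight bound.

\begin{theorem} \label{thm:tight}
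Let $w = \Theta (\log n)$, $U = n^{1 + \Theta (1)}$ and $\log^4 n \leq u \leq n$.  Among deterministic dictionaries with $\Oh{n}$ cells and update cost $u$, the optimal amortized cost of a successful lookup is
\[\Theta \left( 1 + \log \frac{\log n}{\log u} \right)\]
probes.  It can be achieved with unsuccessful lookups taking $\Oh{\log n / \log u}$ probes.
\end{theorem}

In particular, for each sufficiently large constant lookup cost $t$, the optimal update cost is $n^{2^{- \Theta (t)}}$.  Moreover, our lower bound uses only the normal form of Lemma~\ref{lem:normal}, and we can put the dictionary above in that form.  So if insertions are charged only for the cells they change, then the same bound is tight for the worst-case cost of all lookups, successful or not.

\section{Using an Index as a Dictionary} \label{sec:index}

Suppose we have a deterministic index for a text that grows by appending, up to length $n$, over an alphabet of size at least $n^\delta$ for a constant $0 < \delta \leq 1$.  We count the text as part of its memory, and take $w = \Theta (\log n)$.  Let $d = \lfloor 1 / \delta \rfloor + 1$ and choose $d$ disjoint subalphabets of size $\lfloor n^\delta / d \rfloor$.  We treat each string of length $d$ whose $i$th symbol is in the $i$th subalphabet as a key.  There are $\Omega (n^{\delta d})$ keys, and $\delta d > 1$.

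We insert a key by appending it to the text and look it up by searching for it.  Because the subalphabets are disjoint, an inserted key occurs exactly once and any other key does not occur.  For example, if $\delta = 1$ then keys are pairs $a_i b_j$, and in the text $a_3 b_1 a_2 b_7$ the patterns $a_3 b_1$ and $a_2 b_7$ are the only keys that occur.  Thus the index is a dictionary for $\lfloor n / d \rfloor$ keys, in which a search taking $\Oh{m + \occ}$ time is a constant-time lookup.

Binary texts are no easier if patterns are packed into words.  Encode a key with bits $x_1, \ldots, x_d$, where now $d = 2 \lceil \log n \rceil$, as $1110\,x_1 0\,x_2 0 \cdots x_d 0$.  In a concatenation of such codewords, $111$ occurs only at their beginnings, so again an inserted key occurs once and any other key does not occur.  The index is then a dictionary for $\Theta (n / \log n)$ keys, in which each insertion appends $\Oh{\log n}$ symbols.  Applying Corollary~\ref{cor:polynomial} in both cases, we obtain our last theorem.

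\begin{theorem} \label{thm:index}
Consider a deterministic index in $n^{1 + o (1)}$ words for a text of length at most $n$ that grows by appending.  It needs $n^{\Omega (1)}$ amortized time per appended symbol if either
\begin{itemize}
\item the alphabet has size $n^{\Omega (1)}$ and searches take $\Oh{m + \occ}$ time, or
\item the alphabet is binary and searches for packed patterns take $\Oh{1 + m / \log n + \occ}$ time.
\end{itemize}
This holds even if searches only decide whether the pattern occurs and their time is amortized.  For alphabets of size $n$, it holds even if all patterns have length 2.
\end{theorem}

In the first case a polynomial bound is the most one can prove for deciding occurrence.  Ukkonen's algorithm~\cite{Ukk95}, with the child pointers kept in the dictionary of Hagerup et al., takes $\Oh{n^\epsilon}$ amortized time per symbol and decides in $\Oh{m}$ time whether a pattern occurs.  If instead we insist on polylogarithmic updates in linear space, then Theorem~\ref{thm:lower} shows that some patterns of constant length take $\Omega (\log \log n)$ time.  Therefore, over large alphabets, no deterministic version of the length-limited position heap of Gagie et al.\ can combine such updates with optimal search.

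\end{document}
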